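# Connectivity implies rigidity: Ivanov's metaconjecture for cocompact graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider any connected graph whose vertices are finite systems of curves, arcs or subsurfaces of a surface, and on which the mapping class group acts cocompactly. We prove that every automorphism of such a graph induces an automorphism of the curve graph, and that those inducing the identity are local in a precise sense. We also prove two conjectures of Brendle and Margalit. First, a connected complex of regions without holes or corks has the extended mapping class group as its automorphism group. Second, in genus $g$, a normal subgroup of the extended mapping class group that contains an element supported non-peripherally in a one-boundary subsurface of genus less than $g/2$ has the extended mapping class group as its automorphism group and as its abstract commensurator.

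## 1. Introduction

Let $S=S_{g,p}$ be a connected orientable surface of genus $g$ with $p$ punctures and complexity $\xi(S)=3g-3+p\ge 2$. Let $\mathcal C$ be its curve graph. Ivanov, Korkmaz and Luo [I97, Ko, Lu] proved that $\mathrm{Mod}^\pm(S)\to\operatorname{Aut}\mathcal C$ is an isomorphism unless $S$ is $S_{1,2}$ or $S_{2,0}$. We call these two surfaces *exceptional*.

Ivanov's metaconjecture [I06] predicts that every sufficiently rich object naturally associated to $S$ has automorphism group $\mathrm{Mod}^\pm(S)$. It has mostly been verified one graph at a time. An example is the flip graph [KP, AKP], for which Shinkle [Sh] also found finite rigid sets; her introduction lists many other examples.

### Previous general results

* Brendle and Margalit [BM, Theorem 1.7] proved the metaconjecture for connected complexes of regions on a closed surface that have no holes or corks and have a *small* vertex. Roughly, small means contained in a one-boundary subsurface of genus less than $g/3$. McLeay [Mc] treated punctured surfaces under a similar hypothesis. Brendle and Margalit conjectured that smallness is unnecessary ([BM, Conjecture 1.9], [Ma, Conjecture 7.5]).
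* They proved that a normal subgroup $N$ of $\mathrm{Mod}^\pm(S_{g,0})$ has automorphism group and abstract commensurator $\mathrm{Mod}^\pm(S_{g,0})$ if $g\ge 3\hat g(N)+1$ [BM, Theorem 1.1]. Here $\hat g(N)$ measures the genus needed to contain a Nielsen–Thurston component of an element of $N$. They conjectured that $g\ge2\hat g(N)+1$ suffices [BM, Conjecture 1.5].
* For edges not defined by disjointness, Agrawal et al. [A+] treated the graph joining curves that intersect at most $k$ times, when $|\chi(S)|\ge k+512$ or $k=1$.
* Disarlo, Koberda and de la Nuez González [DKN] showed that cocompact graphs of curve and arc systems are interpretable in $\mathcal C$. They proposed a bi-interpretability condition, to be checked for each graph, as the meaning of "sufficiently rich".

### New results

We show that, up to local symmetries, "sufficiently rich" can be taken to mean *connected*. Fix a finite-index subgroup $\Gamma\le \mathrm{Mod}^\pm(S)$.

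**Definition.** A *geometric graph* is a nonempty simplicial graph $X$ with

* an action of $\Gamma$ having finitely many orbits of vertices and edges, and
* an equivariant finite-to-one map $v\mapsto A_v$ from vertices to nonempty finite sets of curves.

We call $A_v$ the *label* of $v$. Its curves may intersect. The vertices can be finite systems of curves, arcs and subsurfaces: label a subsurface by its boundary curves, and an arc by the essential boundary curves of a neighbourhood of the arc and its endpoints. Thus the flip, pants, marking and arc graphs are geometric, as are all complexes of regions.

For sets of curves $A,B$, let $d_S(A,B)$ be the diameter of $A\cup B$ in $\mathcal C$. Multicurves are nonempty unless stated otherwise.

**Theorem A.** *Let $X$ be a connected geometric graph.*

1. *For each $\phi\in\operatorname{Aut}X$ there is a unique $\rho(\phi)\in\operatorname{Aut}\mathcal C$ with*
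$$\sup_{v\in X} d_S\big(A_{\phi v},\,\rho(\phi)A_v\big)<\infty .$$
*The map $\rho$ is a homomorphism extending the natural action of $\Gamma$.*
2. *Let $O$ be an orbit of $K=\ker\rho$. Its setwise stabilizer $\Gamma_O$ contains $\Gamma_v$ for each $v\in O$ and has finitely many orbits on $O$. Moreover $\Gamma_O$ is finite or preserves a multicurve.*

*In particular, if $\Gamma=\mathrm{Mod}^\pm(S)$ and $S$ is not exceptional, then $\operatorname{Aut}X=K\rtimes \mathrm{Mod}^\pm(S)$.*

Some kernel is unavoidable, since one can double every vertex of $X$. Part 2 lets us decide when it is trivial for two large classes of graphs.

Call a multicurve *homogeneous* if its stabilizer in $\mathrm{Mod}^\pm(S)$ permutes its components transitively. Curves, bounding pairs and cut systems are homogeneous.

**Theorem B.** *Suppose $S$ is not exceptional. Let $X$ be any connected $\mathrm{Mod}^\pm(S)$-invariant graph whose vertices are homogeneous multicurves, such that adjacent vertices have uniformly bounded intersection number. Then $\mathrm{Mod}^\pm(S)\to\operatorname{Aut}X$ is an isomorphism.*

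This covers the graphs of [A+] for every $k$, and the cases $S_{0,5}$ and $S_{1,3}$ of Schmutz Schaller's conjecture left open there. It also covers Bowditch's strongly separating curve graph [Bo] whenever that graph is connected. The intersection bound is needed: if nonseparating curves on a closed surface are joined when their algebraic intersection number is $\pm1$, then homologous curves can be interchanged.

A *region* is an isotopy class of connected proper subsurfaces bounded by essential curves. Annuli and pairs of pants are allowed. A *complex of regions* is the disjointness graph on a nonempty $\mathrm{Mod}^\pm(S)$-invariant set of regions. A *hole* is a complementary region of a vertex that contains no vertex. A *cork* is an annular vertex with a complementary region $w$ such that $w$ is a vertex but no proper non-peripheral subregion of $w$ is a vertex.

**Theorem C.** *Suppose $S$ is not exceptional, and let $X$ be a connected complex of regions. Then $\mathrm{Mod}^\pm(S)\to\operatorname{Aut}X$ is an isomorphism if and only if $X$ has no holes and no corks.*

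This proves [BM, Conjecture 1.9] and extends it to punctured surfaces.

Now let $S$ be closed, and let $N\le\mathrm{Mod}^\pm(S)$ be normalized by $\mathrm{Mod}(S)$. A connected essential subsurface $Y$ is *active* if some element of $N$ preserves $Y$ and acts with infinite order on the set of non-peripheral curves of $Y$. Call $N$ *rich* if some active subsurface lies in a region $R$ with connected complement and
$$|\chi(R)|<\tfrac12|\chi(S)|=g-1 .$$

**Theorem D.** *Let $S$ be closed of genus $g\geq3$, and let $N,N'$ be rich. Every isomorphism from a finite-index subgroup of $N$ to a finite-index subgroup of $N'$ is conjugation by a unique element of $\mathrm{Mod}^\pm(S)$. In particular, if $N$ is rich and normal in $\mathrm{Mod}^\pm(S)$, then the natural maps*
$$\mathrm{Mod}^\pm(S)\to\operatorname{Aut}N\to\operatorname{Comm}N$$
*are isomorphisms.*

By the definition in [BM], if $\hat g(N)=k$ then a one-boundary subsurface $R$ of genus $k$ contains a "fitting region" for an element of $N$. Fitting regions are active, and $|\chi(R)|=2k-1$. So Theorem D proves [BM, Conjecture 1.5].

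The strict inequality is sharp. Clay, Mangahas and Margalit [CMM, §1.3] construct normal subgroups with an active half of the surface that are infinite free products of copies of $F_\infty\times F_\infty\times\mathbb Z$. These have uncountable automorphism groups.

**Remark on finite rigidity.** Theorem C cannot be strengthened to an exhaustion by finite rigid sets in the sense of [AL]. On a closed surface of genus at least 3, take as vertices the nonseparating annuli and the connected complements $R_{a,b}$ of pairs of disjoint curves. Theorem C applies. But the only neighbours of $R_{a,b}$ are $a$ and $b$. Any finite subgraph containing $R_{a,b}$ therefore has an embedding that sends $R_{a,b}$ to an annulus.

### Idea of the proof

Let $F_c$ be the set of vertices whose labels are disjoint from a curve $c$. A power $\tau$ of the Dehn twist about $c$ fixes $F_c$ pointwise. Grow balls from $u$ and from $\tau^n u$, for large $n$, stopping wherever they collide. They collide exactly on $F_c$. So large pieces of $F_c$ can be described using the graph alone.

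Sets with such descriptions cannot distinguish one large subsurface projection from another. A shortening argument then shows that automorphisms carry these pieces into some $F_{c'}$. This lets us add curves to $X$ as new vertices, canonically, until $X$ is quasi-isometric to $\mathcal C$. The theorem of Rafi and Schleimer [RS] then applies.

The viewpoint of definable sets is inspired by [DKN], although we use no model theory. The shortening argument is in the spirit of Rips and Sela [RiS].

## 2. Preliminaries

### Rigidity theorems

We use the following known results.

**(R1)** [I97, Ko, Lu] The map $\mathrm{Mod}^\pm(S)\to\operatorname{Aut}\mathcal C$ has finite kernel and finite-index image. For $S_{1,2}$ and $S_{2,0}$, the group $\operatorname{Aut}\mathcal C$ is $\mathrm{Mod}^\pm(S_{0,5})$ and $\mathrm{Mod}^\pm(S_{0,6})$ respectively.

**(R2)** [RS] Every quasi-isometry of $\mathcal C$ is at bounded distance from a unique automorphism. The complement of every ball in $\mathcal C$ is connected [RS, §4].

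**(R3)** [BKMM, Theorem 1.1] If $S\neq S_{1,2}$, every quasi-isometry of $\mathrm{Mod}^\pm(S)$ is at bounded distance from a left multiplication. The bound depends only on $S$ and the quasi-isometry constants.

**(R4)** [I92] An infinite group of mapping classes containing no pseudo-Anosov element has a nonempty canonical reduction system. This is a multicurve preserved by the normalizer of the group.

We also use that curve stabilizers are finitely generated, and that a curve with finite orbit under the stabilizer of a multicurve belongs to that multicurve.

### Subsurface projections

We follow [MM1, MM2]. A *domain* is an annulus about a curve, or a connected essential subsurface $Y$ with $\xi(Y)\ge1$, possibly $S$ itself. Its *level* is $0$ for an annulus and $\xi(Y)$ otherwise.

A curve *cuts* $Y$ if it cannot be isotoped off $Y$. It then has a projection $\pi_Y$ to the curve graph $\mathcal C(Y)$, which is unbounded and hyperbolic. A set of curves cuts $Y$ if one of its members does. For such sets put
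$$d_Y(A,B)=\operatorname{diam}\big(\pi_Y(A)\cup\pi_Y(B)\big).$$

Distinct domains are nested, disjoint, or *overlapping*, meaning that the boundary of each cuts the other. An annulus about a boundary curve of $Y$ counts as disjoint from $Y$. Proper nesting strictly increases the level.

Let $\mathrm{Mod}(Y)\le\mathrm{Mod}(S)$ consist of the classes supported in $Y$. It is finitely generated and acts coboundedly on $\mathcal C(Y)$. Pseudo-Anosov classes of $Y$ act loxodromically, as does the twist if $Y$ is an annulus.

Let $\mu$ be the set of curves of a complete clean marking. It cuts every domain. There is a constant $M$ such that the following hold for all $h\in\mathrm{Mod}^\pm(S)$.

**(P1)** For each finite set of curves $A$, the diameter of $\pi_Y(A)$ is bounded independently of $Y$. For each $C$, only finitely many $h$ satisfy $\sup_Y d_Y(\mu,h\mu)\le C$ [MM2].

**(P2)** If $Y,Z$ overlap, then $\min\{d_Y(h\mu,\partial Z),\,d_Z(h\mu,\partial Y)\}\le M$ [Be].

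**(P3)** Let $Z\subsetneq Y$. A geodesic of $\mathcal C(Y)$ whose vertices all cut $Z$ has projection to $\mathcal C(Z)$ of uniformly bounded diameter [MM2, Theorem 3.1]. Consequently, $d_Z(\mu,h\mu)>M$ implies $d_Y(\mu,\partial Z)\le d_Y(\mu,h\mu)+M$.

**(P4)** For each $C$ there is $m$ with the following property. If $d_{Z_i}(\mu,h\mu)>M$ for distinct domains $Z_1,\dots,Z_m$, then $d_Y(\mu,h\mu)>C$ for some domain $Y$ properly containing some $Z_i$ [BHS, Lemma 2.5].

**(P5)** If $Y,Z$ are disjoint and the level of $Y$ is at least that of $Z$, then $d_Y(h\mu,fh\mu)\le M$ for all $f\in\mathrm{Mod}(Z)$.

To see (P5), note that $f$ acts trivially on $\mathcal C(Y)$ unless both domains are annuli. In that case $f$ fixes a curve cutting $Y$ and all its images under twisting about $Y$. These curves have coarsely dense projection to $\mathcal C(Y)$.

### Two elementary lemmas

For a geometric graph $X$ and a domain $Z$, let $F_Z$ be the set of vertices whose labels do not cut $Z$. For $v\notin F_Z$ put
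$$t_Z(v)=d_Z(\mu,A_v).$$
When $Z$ is the annulus about $c$, we write $F_c$ for $F_Z$.

**Lemma 2.1.** *There are an integer $\lambda$ and finite-index subgroups $G_Z\le\Gamma\cap\mathrm{Mod}(Z)$ such that for every domain $Z$:*

* *(a) $d_Z(A_v,A_w)\le\lambda$ for equal or adjacent vertices $v,w\notin F_Z$;*
* *(b) $G_Z$ fixes $F_Z$ pointwise;*
* *(c) every $G_Z$-orbit is $\lambda$-dense in $\mathcal C(Z)$.*

*Proof.* Part (a) follows from (P1) and cocompactness. Let $m$ bound the number of vertices with any given label. The group $\Gamma\cap\mathrm{Mod}(Z)$ fixes the label of each $v\in F_Z$, so the stabilizer of $v$ has index at most $m$ in it. Let $G_Z$ be the intersection of its subgroups of index at most $m$. This has finite index and satisfies (b). The definition is equivariant, and there are finitely many orbits of domains, so (c) holds for large $\lambda$. ∎

Call a curve *basic* if it is nonseparating or bounds a twice-punctured disc. The complement of a basic curve has exactly one component that is not a three-holed sphere. Let $\mathcal B\subset\mathcal C$ be the subgraph spanned by the basic curves.

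**Lemma 2.2.** *The graph $\mathcal B$ is connected, isometrically embedded and $1$-dense in $\mathcal C$.*

*Proof.* A non-basic curve separates $S$, and each side contains a basic curve. This gives density. If a non-basic curve is an interior vertex of a geodesic, its two neighbours intersect, so they lie on the same side. Replace it by a basic curve on the other side, and repeat. ∎

## 3. The key proposition

For a set $D$ of vertices, let $\operatorname{St}D$ consist of $D$ and all its neighbours. Put $\partial D=\operatorname{St}D\setminus D$.

**Proposition 3.1.** *Let $X,X'$ be geometric graphs, and let $\phi$ be an isomorphism from $X$ onto a component of $X'$. Let $c$ be a curve and $U$ a component of $X\setminus F_c$. Then some curve is disjoint from the labels of all vertices of $\phi(\partial U)$.*

### Constructible sets

The *constructible* sets of a graph form the smallest family of vertex sets that contains the singletons and is closed under set difference and under $D\mapsto\operatorname{St}D$. An isomorphism onto a component preserves constructibility.

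**Lemma 3.2.** *For each constructible set $D$ in a geometric graph there is an integer $\kappa$ with the following property. For every domain $Z$, every $f\in G_Z$ and every $v\notin F_Z$ with $t_Z(v),t_Z(fv)\ge\kappa$,*
$$v\in D\iff fv\in D .$$

*Proof.* For $D=\{x\}$, use (P1) to choose $\kappa$ larger than every $t_Z(x)$ that is defined. Then neither $v$ nor $fv$ is $x$. For a difference of two sets, take the larger constant.

Suppose $\kappa$ works for $D$. We show that $\kappa+\lambda$ works for $\operatorname{St}D$. Let $v$ be equal or adjacent to $w\in D$. If $w\in F_Z$, then $fw=w\in D$. Otherwise $t_Z(w),t_Z(fw)\ge\kappa$, so again $fw\in D$. In both cases $fv\in\operatorname{St}D$. The converse follows by using $f^{-1}$. ∎

### Shortening

Fix a nonprincipal ultrafilter on $\mathbb N$. In the rest of this section, statements about sequences are understood termwise for almost every index. Sequences that agree almost everywhere are identified. A sequence of nonnegative numbers is *bounded* if it is bounded on a set in the ultrafilter, and *infinite* otherwise.

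For a sequence $h=(h_n)$ in $\Gamma$, let $\mathcal L(h)$ be the set of sequences of domains $Z=(Z_n)$ for which $d_Z(\mu,h\mu)$ is infinite. By (P1), $\mathcal L(h)$ is empty exactly when $h$ is constant.

Suppose $\mathcal L(h)$ is nonempty. Let $k$ be the largest level of a member, and let $m$ be the number of members of level $k$. The supremum of $d_Y(\mu,h_n\mu)$ over domains $Y$ of level greater than $k$ is a bounded sequence. So $m$ is finite by (P4).

Define the *complexity* of $h$ to be $(k,m)$, and give constant sequences complexity $(-1,0)$. The lexicographic order on complexities is a well-order.

**Lemma 3.3.** *Let $Z\in\mathcal L(h)$ have the largest level $k$, and let $f_n\in G_{Z_n}$. If $Z\notin\mathcal L(fh)$, then $fh$ has smaller complexity than $h$.*

*Proof.* Among sequences $W$ overlapping $Z$, let $\mathcal L^-$ consist of those with $d_W(\mu,\partial Z)$ infinite. Let $\mathcal L^+$ consist of those with $d_W(\partial Z,h\mu)$ infinite.

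If $W\in\mathcal L^-$, then $d_Z(\mu,\partial W)$ is bounded by (P2). Hence $d_Z(\partial W,h\mu)$ is infinite, and $d_W(\partial Z,h\mu)$ is bounded by (P2) again. Thus $W\in\mathcal L(h)\setminus\mathcal L^+$. By symmetry, $\mathcal L^-$ and $\mathcal L^+$ are disjoint subsets of $\mathcal L(h)$.

Let $Y\in\mathcal L(fh)$ have level at least $k$. Then $Y$ is neither equal to $Z$ nor nested in $Z$. There are three cases.

* *$Z\subsetneq Y$.* Then $d_Y(\mu,h\mu)$ is bounded, by maximality of $k$. By (P3), so are $d_Y(\mu,\partial Z)$ and $d_Y(\partial Z,h\mu)$. Since $f$ preserves $Y$ and $\partial Z$, the last quantity equals $d_Y(\partial Z,fh\mu)$. This contradicts $Y\in\mathcal L(fh)$.
* *$Y$ is disjoint from $Z$.* Then $Y\in\mathcal L(h)$ by (P5).
* *$Y$ overlaps $Z$.* Then
$$d_Y(\mu,fh\mu)\le d_Y(\mu,\partial Z)+d_{f^{-1}Y}(\partial Z,h\mu),$$
so $Y\in\mathcal L^-$ or $f^{-1}Y\in\mathcal L^+$.

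Send $Y$ to itself if it is disjoint from $Z$ or lies in $\mathcal L^-$, and to $f^{-1}Y$ otherwise. This is a level-preserving injection from the members of $\mathcal L(fh)$ of level at least $k$ into $\mathcal L(h)\setminus\{Z\}$. ∎

### Proof of Proposition 3.1

**Step 1: colliding balls.** Let $\tau\in\Gamma$ be a nontrivial power of the twist about $c$ that fixes $F_c$ pointwise. Fix $u\in U$. Let $D_j$ be the ball of radius $j$ about $u$ in the path metric of $U$. Put $P_j=F_c\cap\operatorname{St}D_j$. The sets $P_j$ increase to $\partial U$. For all $n$ and $j$,
$$\operatorname{St}(\tau^nD_j)=\tau^nD_{j+1}\sqcup P_j. \tag{1}$$

By Lemma 2.1(a), the labels of $D_j$ have bounded projection to the annulus about $c$. Since $\tau$ acts loxodromically there,
$$D_j\cap\tau^nD_j=\emptyset\quad\text{when $|n|$ is large in terms of $j$}. \tag{2}$$

Given $j$, choose $n$ with $D_{j+1}\cap\tau^nD_{j+1}=\emptyset$. For $i\le j$, equation (1) gives
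$$D_{i+1}=\operatorname{St}D_i\setminus\operatorname{St}(\tau^nD_i),\qquad \tau^nD_{i+1}=\operatorname{St}(\tau^nD_i)\setminus\operatorname{St}D_i .$$
By induction these sets are constructible. Hence so is $P_j=\operatorname{St}D_j\setminus D_{j+1}$, and so is $\phi(P_j)$.

**Step 2: a minimal sequence.** From now on $F_Z$, $G_Z$, $t_Z$ and $\lambda$ refer to $X'$. Put $V_{n,L}=\phi(\tau^nD_L)$.

Suppose the proposition fails. Then the labels of $\phi(\partial U)$ fill $S$, so finitely many of them fill. Thus there are $L_0$ and a finite set $\Pi\subset\phi(P_{L_0})$ such that every domain is cut by the label of some vertex of $\Pi$. By (1), each vertex of $\Pi$ has a neighbour in $V_{n,L_0}$ for every $n$.

Choose $x\in X'$ whose $\Gamma$-orbit contains $\phi(\tau^nu)$ for almost every $n$. Let $E$ be the set of sequences $h$ in $\Gamma$ such that, for some $L$ independent of $n$,
$$h_nx\in V_{n,L}.$$
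Then $E$ is nonempty, and by (2) it contains no constant sequence.

Choose $h\in E$ of least complexity, with a corresponding $L\geq L_0$. Choose $Z\in\mathcal L(h)$ of the largest level. We will find $f_n\in G_{Z_n}$ with $fh\in E$ and $d_Z(\mu,fh\mu)$ bounded. By Lemma 3.3 this is a contradiction.

**Step 3: surgery.** Put $w=hx$. If $w\in F_Z$, use Lemma 2.1(c) to choose $f$ with $d_Z(\mu,fh\mu)$ bounded. Then $fw=w$, so $fh\in E$, as required.

Assume $w\notin F_Z$. By (P1),
$$d_Z(A_w,h\mu)=d_{h^{-1}Z}(A_x,\mu)\quad\text{is bounded}. \tag{3}$$
Hence $t_Z(w)$ is infinite.

Choose $y\in\Pi$ with $y\notin F_Z$. Then $t_Z(y)$ is bounded by (P1). There is a path of length at most $2L+1$ from $w$ to $y$ whose vertices other than $y$ lie in $V_{n,L}$. By Lemma 2.1(a), this path meets $F_Z$. Let
$$w=w_0,w_1,\dots,w_\ell$$
be its initial segment up to the first vertex in $F_Z$. Then $\ell\le2L$, all the $w_i$ lie in $V_{n,L}$, and $t_Z(w_i)$ is infinite for $i<\ell$.

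Let $\kappa$ be the constant of Lemma 3.2 for $\phi(P_{3L})$. By Lemma 2.1(c), we can choose $f$ so that $t_Z(fw)$ is bounded but at least $\kappa+2L\lambda$. Then $t_Z(fw_i)\ge\kappa$ for $i<\ell$.

The vertices $w_i$ avoid $\phi(P_{3L})$, because $V_{n,L}$ does. By Lemma 3.2, so do the vertices $fw_i$ for $i<\ell$. Also $fw_\ell=w_\ell$.

Thus the path $fw_\ell,\dots,fw_0$ starts in $V_{n,L}$, has length at most $2L$, and avoids $\phi(P_{3L})$. By (1), it ends in $V_{n,3L}$. So $fh\in E$. Finally, $d_Z(\mu,fh\mu)\le t_Z(fw)+d_Z(A_w,h\mu)$ is bounded by (3). ∎

## 4. Walls and the proof of Theorem A

In this section $X$ is a connected geometric graph.

**Lemma 4.1.** *There is $r_0$ such that, for every curve $c$, all vertices $v$ with $d_S(c,A_v)\ge r_0$ lie in a single component $U_c$ of $X\setminus F_c$.*

*Proof.* Let $Q$ be a finite connected subgraph of $X$. For representatives $a$ of the finitely many orbits of curves, put $X_a=\Gamma_aQ$. Extend by $X_{ha}=hX_a$. If $Q$ is large enough, then:

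* each $X_a$ is connected, since $\Gamma_a$ is finitely generated;
* $X_a$ meets $X_b$ whenever $a,b$ are disjoint, since there are finitely many orbits of such pairs;
* $v\in X_a$ whenever $a\in A_v$, since there are finitely many orbits of such pairs.

There is $r$ such that $d_S(a,A_v)\le r$ for all $a$ and all $v\in X_a$. So $X_a$ misses $F_c$ when $d_S(a,c)>r+1$. By (R2), the union of these $X_a$ is connected. It contains every vertex whose label is sufficiently far from $c$. ∎

Define the *wall* $H_c=X\setminus U_c$, and put $B_c=\partial U_c$. These sets depend equivariantly on $c$, and
$$B_c\subset F_c\subset H_c .$$
Since $X$ is connected, they are all empty or all nonempty. In the second case call $c$ *elliptic*.

**Lemma 4.2.** *For each $\phi\in\operatorname{Aut}X$ and each curve $c$, there is a curve $c'$ with $\phi(H_c)\subset H_{c'}$.*

*Proof.* Labels are unbounded in $\mathcal C$ and vary by at most $\lambda$ along edges. So every $U_a$ contains balls of $X$ of arbitrarily large radius. By cocompactness, every ball of sufficiently large radius contains vertices $v,w$ with $d_S(A_v,A_w)\geq2r_0$. No wall contains such a ball.

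Proposition 3.1 gives $c'$ with $\phi(B_c)\subset F_{c'}$. The connected set $\phi^{-1}(U_{c'})$ therefore misses $B_c$, so it lies in $U_c$ or in $H_c$. It contains arbitrarily large balls, so it lies in $U_c$. ∎

**Lemma 4.3.** *Suppose $c$ is elliptic, $c'\ne c$ and $H_c\subset H_{c'}$. Then $c'$ lies in a component $Y$ of $S\setminus c$, and $B_c\subset F_Y$. Moreover $H_c\neq H_{c'}$.*

*Proof.* If $c'$ crosses $c$, let $Y$ be the annulus about $c$. Otherwise let $Y$ be the component of $S\setminus c$ containing $c'$. In either case $Y$ is cut by $c'$ and by every curve crossing $c$. Choose $f\in G_Y$ acting loxodromically on $\mathcal C(Y)$. It fixes $c$, so $H_c\subset H_{f^nc'}$ for all $n$.

Let $v\in B_c$. Choose a path from $v$ to a vertex $z$ with $d_S(c,A_z)\ge r_0+d_S(c,c')$, with all vertices other than $v$ in $U_c$. For each $n$ we have $v\in H_{f^nc'}$ and $z\in U_{f^nc'}$. So the path meets $F_{f^nc'}$.

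A label that cuts $Y$ crosses $f^nc'$ for all large $n$. This applies to every vertex of the path other than $v$. Hence $v\in F_{f^nc'}$ for all large $n$, and therefore $v\in F_Y$. It follows that $f$ fixes $v$, so $v\in F_{c'}$.

Suppose $c'$ crosses $c$. The same argument applies to each $\Gamma_c$-translate of $c'$. So $A_v$ is disjoint from $c$ and from all these translates. This is impossible, because together they fill $S$.

Finally, suppose $H_c=H_{c'}$. Then $H_{c'}=H_{f^nc'}$ for all $n$. But $c'$ and $f^nc'$ cross for large $n$, which we have just ruled out. ∎

By Lemma 4.3, a nonempty wall determines its curve, and a chain of nonempty walls has at most $\xi(S)$ members. So every nonempty wall lies in a maximal one.

*Automorphisms permute the maximal nonempty walls.* Indeed, Lemma 4.2 applied to $\phi$ and $\phi^{-1}$ gives
$$H_c\subset\phi^{-1}(H_{c'})\subset H_{c''},$$
where we may take $H_{c'}$ maximal. If $H_c$ is maximal, both inclusions are equalities.

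Form a graph $X^+$ from $X$ as follows. For each maximal nonempty wall $H_c$, add a vertex with label $\{c\}$ and join it to all of $B_c$. The curves disjoint from $A_v$ fall into finitely many $\Gamma_v$-orbits, so there are finitely many orbits of new edges. Thus $X^+$ is a connected geometric graph.

The set $B_c$ consists of the vertices of $H_c$ with a neighbour outside $H_c$. Hence *the action of $\operatorname{Aut}X$ extends to $X^+$*, compatibly with the action of $\Gamma$.

**Lemma 4.4.** *If a basic curve $c$ is elliptic for $X$, then $\{c\}$ is the label of a vertex of $X^+$.*

*Proof.* This is clear if $H_c$ is maximal. Otherwise Lemma 4.3 gives $B_c\subset F_Y$, where $Y$ is the only component of $S\setminus c$ that is not a three-holed sphere. The only curve not cutting $Y$ is $c$. So every vertex of $B_c$ already has label $\{c\}$. ∎

### Proof of Theorem A

Labels are coarsely dense in $\mathcal C$, so $\rho(\phi)$ is unique by (R2) if it exists. Uniqueness implies that $\rho$ is a homomorphism extending the action of $\Gamma$. We prove existence together with the following statement:

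$(\ast)$ *The labels of each $K$-orbit form a bounded subset of $\mathcal C$.*

*Case 1: no curve is elliptic.* Then every label fills $S$, so vertex stabilizers are finite and $X$ is locally finite. By the Švarc–Milnor lemma and (R1), there is a quasi-isometry $j:X\to\operatorname{Aut}\mathcal C$ with $d_S(A_v,j(v)\mu)$ bounded. Automorphisms of $X$ give quasi-isometries of the group $\operatorname{Aut}\mathcal C$ with uniform constants. By (R1) and (R3), there is $\rho(\phi)$ such that the distance from $j(\phi v)$ to $\rho(\phi)j(v)$ is bounded independently of $v$ and $\phi$. This proves existence and $(\ast)$.

*Case 2: some curve is elliptic.* Put $X_0=X$ and $X_{i+1}=X_i^+$. The group $\operatorname{Aut}X$ acts on each $X_i$. Let $\mathcal A_i$ be the $\Gamma$-invariant set of curves $a$ such that $\{a\}$ is a label in $X_i$.

The set $\mathcal A_1$ is nonempty. By Lemma 4.4, $\mathcal A_{i+1}$ contains every basic curve within distance 1 of $\mathcal A_i$. By Lemma 2.2 and the finiteness of the number of orbits of curves, some $\mathcal A_i$ contains $\mathcal B$. Fix this $i$.

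Sending a vertex to a curve in its label gives a coarsely Lipschitz map $X_i\to\mathcal C$. Sending a basic curve $a$ to a vertex labelled $\{a\}$ gives a map $\mathcal B\to X_i$. By cocompactness, the second map is coarsely Lipschitz and has coarsely dense image. So $X_i\to\mathcal C$ is a quasi-isometry by Lemma 2.2. Now (R2) provides $\rho(\phi)$.

The graph $X_i$ is hyperbolic with infinite boundary. Each element of $K$ acts on it isometrically with bounded displacement, and so fixes the boundary pointwise. Hence $K$ moves a centre of a fixed ideal triangle by a uniformly bounded amount. Its orbits in $X_i$ are therefore bounded, which proves $(\ast)$.

It remains to prove part 2. Since $K$ is normal, $\Gamma$ permutes the $K$-orbits. So any element of $\Gamma$ sending one point of $O$ into $O$ lies in $\Gamma_O$. Thus $\Gamma_O$ contains each $\Gamma_v$ with $v\in O$, and has finitely many orbits on $O$. By $(\ast)$, it contains no pseudo-Anosov element. Apply (R4). ∎

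## 5. Multicurves and regions

Here $\Gamma=\mathrm{Mod}^\pm(S)$. Label a multicurve by itself, and a region $v$ by its set of boundary curves $\partial v$. The graphs in Theorems B and C are then geometric. By Theorem A, we need only decide when $K$ is trivial.

Vertex stabilizers are infinite, so for each $K$-orbit $O$ the group $\Gamma_O$ preserves a multicurve $m(O)$. For $v\in O$, the subgroup $\Gamma_v\le\Gamma_O$ has finite index in the stabilizer of the multicurve $A_v$. Therefore
$$\emptyset\neq m(O)\subset A_v\qquad\text{for all }v\in O. \tag{4}$$

### Proof of Theorem B

For $v\in O$, the nonempty subset $m(O)$ of $v$ is $\Gamma_v$-invariant. Homogeneity gives $v=m(O)$. So $O$ is a single vertex. ∎

### Proof of Theorem C

The "only if" direction is due to Brendle and Margalit [BM, §2] in the closed case, and the argument is the same in general. A cork can be interchanged with its complementary vertex. If $Q$ is a hole of $v$, then $v$ is not an annulus, and its infinitely many $\mathrm{Mod}(v\cup Q)$-translates have the same neighbours. In either case some transposition of two vertices is an automorphism, and it lies in $K$.

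Now suppose there are no holes or corks.

**Step 1: if $v,w$ lie in one $K$-orbit $O$, then $\partial v$ can be isotoped off $w$.**

If $v$ is an annulus, this follows from (4). Assume it is not. Let $\Omega$ be the set of curves that can be isotoped off every member of $O$. This set is $\Gamma_v$-invariant.

Let $Q$ be a complementary region of $v$. It contains a vertex $u$, which is adjacent to $v$. Choose $a\in m(Ku)$. For every $\phi\in K$, the region $\phi u$ is disjoint from $\phi v$, and $a\in\partial(\phi u)$ by (4). So $a\in\Omega$.

The subgroup of $\Gamma_v$ preserving $Q$ contains $\mathrm{Mod}(Q)$. It also permutes the boundary circles of $Q$ transitively, since $v$ and $Q$ are connected. So the translates of $a$ either include all of $\partial Q$ or fill $Q$. In both cases $\partial Q\subset\Omega$. As $Q$ was arbitrary, $\partial v\subset\Omega$.

**Step 2: $K$ preserves boundaries.**

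Apply Step 1 in both directions. The boundaries of $v$ and $w$ do not cross, and neither region contains a boundary curve of the other non-peripherally. So distinct members of $O$ are disjoint, and $O$ is finite. Each curve of $\partial w$ then has finite $\Gamma_v$-orbit, and so lies in $\partial v$. By symmetry, $\partial w=\partial v$.

**Step 3: $K$ is trivial.**

Suppose $w=\phi v\ne v$ with $\phi\in K$. No vertex $u$ is a proper non-peripheral subregion of $w$. Indeed, such a $u$ would be adjacent to $v$, so $\phi u$ would be disjoint from $w$. But $\partial(\phi u)=\partial u$ contains a non-peripheral curve of $w$. Likewise no vertex is a proper non-peripheral subregion of $v$.

If one of $v,w$ is an annulus, the other is a complementary region of it, and we have a cork. So neither is an annulus. They are disjoint with the same boundary, so $S=v\cup w$.

Since $X$ is connected and infinite, $v$ or $w$ has a further neighbour $z$. This must be an annulus about a curve of $\partial v$. If $\partial v$ is connected, then $z$ is a cork. So $\partial v$ is disconnected and $z$ is nonseparating. Hence all nonseparating annuli are vertices.

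It follows that $v$ contains no non-peripheral curve that is nonseparating in $S$. So $v$ has genus zero, and no non-peripheral curve of $v$ separates two of its boundary circles. This forces $v$ to be a three-holed sphere, counting punctures as holes. The same holds for $w$. Then $S$ has positive genus and $\chi(S)=-2$, so $S$ is exceptional. This is a contradiction. ∎

## 6. Normal subgroups

Now $S$ is closed of genus $g\geq 3$ and $\Gamma=\mathrm{Mod}(S)$. Thus $\mathcal B$ is the graph of nonseparating curves. Let $\Lambda$ be the kernel of the action of $\Gamma$ on $H_1(S;\mathbb Z/3)$. Restrictions to subsurfaces are taken modulo boundary twists. We use two results from [I92].

**(I1)** If $f\in\Lambda$ preserves a multicurve, then it preserves each curve, its sides, and each complementary component. Its restriction to each component is trivial or has infinite order.

**(I2)** Every subgroup $P\le\Lambda$ preserves a possibly empty multicurve $\sigma$ with the following property. The restriction of $P$ to each component of $S\setminus\sigma$ is trivial, or is generated by one pseudo-Anosov class, or contains two independent pseudo-Anosov classes.

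Let $\mathcal Y(P)$ be the set of components of the third kind. This set does not depend on $\sigma$. Indeed, suppose $P$ preserves a domain $Y$ and some element of $P$ is pseudo-Anosov on $Y$. Then $\sigma$ does not cut $Y$, so $Y$ lies in a component on which $P$ acts irreducibly. Since $P$ fixes $\partial Y$, that component is $Y$.

### A graph visible in the group

**Lemma 6.1.** *A subgroup $P\le\Lambda$ is abelian if and only if $\mathcal Y(P)=\emptyset$. For $P,Q\le\Lambda$, the groups $[P,P]$ and $[Q,Q]$ commute if and only if each member of $\mathcal Y(P)$ is disjoint from each member of $\mathcal Y(Q)$.*

*Proof.* Write elements of $P$ as products of classes supported in the components of $S\setminus\sigma$. On a component where $P$ restricts to a cyclic group, these factors commute, since boundary twists are central. So $[P,P]$ is supported in $\bigcup\mathcal Y(P)$. This proves the first assertion and the "if" part of the second.

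Conversely, suppose the commutator subgroups commute, and let $Y\in\mathcal Y(P)$. The group $[P,P]$ contains elements $f_1,f_2$ that restrict to independent pseudo-Anosov classes on $Y$. Any $h\in[Q,Q]$ preserves the canonical reduction system of $f_1$, so it preserves $Y$ by (I1). Its restriction to $Y$ commutes with those of $f_1$ and $f_2$. It therefore has finite order, and is trivial by (I1).

Thus $[Q,Q]$ fixes every curve in $Y$. But it fixes no curve that cuts a member of $\mathcal Y(Q)$. So $Y$ is disjoint from all these members. ∎

Let $N$ be rich, and let $N_1$ have finite index in $N\cap\Lambda$. The next lemma is a version of the commutator trick of [BM].

**Lemma 6.2.** *If a domain $Y'$ contains an active domain $Y$, then $N_1$ contains two elements supported in $Y'$ that restrict to independent pseudo-Anosov classes of $Y'$. In particular, $Y'$ is active.*

*Proof.* After taking a power, there are $f\in N\cap\Lambda$ preserving $Y$ and a non-peripheral curve $a\subset Y$ with $fa\ne a$. The commutator $[f,T_a]=T_{fa}T_a^{-1}$ lies in $N\cap\Lambda$. It is supported in $Y'$ and restricts nontrivially to $Y'$.

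So the restriction of $N\cap\Lambda\cap\mathrm{Mod}(Y')$ to $Y'$ is infinite, by (I1). It is normalized by $\mathrm{Mod}(Y')$. By (R4) it contains a pseudo-Anosov class, and by conjugation it contains an independent one. Take powers lying in $N_1$. ∎

The *reduction* of a graph is obtained by deleting isolated vertices and identifying vertices with the same neighbours.

Consider the graph whose vertices are the nonempty families of pairwise disjoint active domains. Join two families if each member of one is disjoint from each member of the other. Let $X_N$ be the reduction of this graph.

For a family $\mathcal Y$, let $\mathcal Y^\perp$ be the set of active components of its complement. By Lemma 6.2, these are the maximal active domains disjoint from $\mathcal Y$. So $\mathcal Y^\perp$ determines, and is determined by, the neighbours of $\mathcal Y$. Labelling by the boundary curves of $\mathcal Y^\perp$ makes $X_N$ a geometric graph.

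Now consider the graph whose vertices are the nonabelian subgroups of $N_1$, with two joined when their commutator subgroups commute. By Lemma 6.2, every nonempty family of disjoint active domains has the form $\mathcal Y(P)$ with $P\le N_1$. By Lemma 6.1, the map $P\mapsto\mathcal Y(P)$ preserves both adjacency and non-adjacency. So this graph also has reduction $X_N$.

Consequently, an isomorphism $\alpha:N_1\to N_1'$ onto a finite-index subgroup of $N'\cap\Lambda$ induces an isomorphism
$$\phi:X_N\to X_{N'},\qquad \phi(fv)=\alpha(f)\phi(v)\quad(f\in N_1). \tag{5}$$

Let $R$ be the region in the definition of richness. It is active by Lemma 6.2. Say $R$ has genus $k$ and $b$ boundary circles, and its complement $R^c$ has genus $k'$. The Euler characteristic hypothesis says that $k<k'$.

**Lemma 6.3.** *The graph $X_N$ has a $\Gamma$-invariant component.*

*Proof.* It suffices to show that the disjointness graph on the translates of $R$ is connected. We use Putman's method [Pu]: it is enough to join $R$ to its image under each member of a generating set.

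View $S$ as the double of a rectangle with $g$ holes in a horizontal row. Lickorish's generators [FM] are the twists about:

* the boundaries of the holes;
* the doubles of horizontal segments joining consecutive holes;
* the doubles of vertical segments joining the holes to the bottom edge.

If $b=1$, cut the rectangle vertically between holes $k$ and $k+1$. If $b\ge2$, cut from the bottom edge to hole $k+1$, then along the horizontal segments as far as hole $k+b-1$, and then to the top edge. By change of coordinates, we may take $R$ to be the double of the left piece.

Each generating curve $a$ is either disjoint from $\partial R$ or meets $R^c$ in a single nonseparating arc. In the first case $T_aR=R$. In the second, cut $R^c$ along that arc. The resulting genus and number of boundary circles are $(k',b-1)$ if $b\ge2$, and $(k'-1,2)$ if $b=1$.

Since $k<k'$, further cuts along nonseparating arcs give a subsurface $R'$ of type $(k,b)$. Its complement is $R$ with bands attached, so is connected. Thus $R'$ is a translate of $R$. It is disjoint from $R\cup a$, and hence from both $R$ and $T_aR$. ∎

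**Lemma 6.4.** *Suppose $r:\mathcal B\to\mathcal C$ satisfies $d_S(r(fc),fr(c))\le C$ for all $f\in N_1$ and $c\in\mathcal B$. Then $d_S(c,r(c))\le C+2$ for all $c$. In particular, $N_1$ has trivial centralizer in $\mathrm{Mod}^\pm(S)$.*

*Proof.* Since $k'\ge1$, each $c\in\mathcal B$ is disjoint from some translate $R'$ of $R$. By Lemma 6.2, choose $f\in N_1$ supported in $R'$ and pseudo-Anosov there. Then $fc=c$, so $d_S(r(c),f^nr(c))\le C$ for all $n$.

For large $n$, a geodesic from $r(c)$ to $f^nr(c)$ contains a curve not cutting $R'$, by (P3). Such a curve is within distance 2 of $c$. This proves the bound. The last assertion follows from (R2), since $\mathrm{Mod}^\pm(S)$ acts faithfully on $\mathcal C$. ∎

### Proof of Theorem D

Let $\alpha:N_0\to N_0'$ be an isomorphism between finite-index subgroups of $N$ and $N'$. Put $N_1=N_0\cap\Lambda\cap\alpha^{-1}(\Lambda)$. This is a finite-index normal subgroup of $N_0$. Let $\phi$ be the isomorphism (5).

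Let $X$ be the component given by Lemma 6.3. It is a connected geometric graph, and $\phi$ maps it onto a component of $X_{N'}$. Its labels are multicurves. Every multicurve is disjoint from some nonseparating curve, so every $c\in\mathcal B$ is elliptic for $X$.

By Proposition 3.1, the labels of $\phi(B_c)$ form a nonempty set of diameter at most 2 in $\mathcal C$. Choose $q(c)\in\mathcal B$ within distance 1 of this set.

For disjoint $c,c'\in\mathcal B$, the distance in $X$ between $B_c$ and $B_{c'}$ is uniformly bounded, since there are finitely many orbits of such pairs. Hence $q:\mathcal B\to\mathcal B$ is coarsely Lipschitz. By (5),
$$d_S\big(q(fc),\,\alpha(f)q(c)\big)\le4\qquad(f\in N_1). \tag{6}$$

The same construction for $\alpha^{-1}$ gives a coarsely Lipschitz map $q'$. Lemma 6.4, for $N$ and for $N'$, shows that $q'q$ and $qq'$ are at bounded distance from the identity. So $q$ is a quasi-isometry.

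By Lemma 2.2 and (R2), $q$ is at bounded distance from some $h\in\mathrm{Mod}^\pm(S)$. By (6), $hf$ and $\alpha(f)h$ are at bounded distance on $\mathcal C$ for each $f\in N_1$. So they are equal, by (R2).

The homomorphism $\beta(x)=h^{-1}\alpha(x)h$ on $N_0$ is thus the identity on $N_1$. For $x\in N_0$ and $f\in N_1$,
$$\beta(x)f\beta(x)^{-1}=\beta(xfx^{-1})=xfx^{-1}.$$
So $x^{-1}\beta(x)$ centralizes $N_1$, and it is trivial by Lemma 6.4. Hence $\alpha$ is conjugation by $h$. Lemma 6.4 also shows that $h$ is unique. ∎
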